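\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tO}{\tilde{O}}
\newcommand{\cL}{\mathcal{L}}

\title{All-Pairs Connectivity Augmentation and Splitting-off\\ in Deterministic Poly-logarithmic Maximum Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic almost-linear time algorithm for edge connectivity augmentation with arbitrary requirements: given a weighted undirected graph and a separate connectivity target for each of a list of vertex pairs, add edges of minimum total weight so that every target is met. We obtain the same running time for Mader's splitting-off theorem, which removes a vertex by pairing up its edges while preserving the connectivity of all remaining pairs.

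Both algorithms make $O(\log^4 m)$ calls to a Gomory-Hu tree subroutine on inputs of size $m$. By a recent theorem of Probst Gutenberg and Yuan, their running time is therefore within a polylogarithmic factor of one maximum flow computation. The previous best algorithms for these problems make a linear number of Gomory-Hu tree calls (Lau and Yung, SICOMP 2013). Almost-linear time was known only when a single target applies to all pairs of a terminal set, and only with randomization (Cen, He, Li and Panigrahi, SODA 2023).
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \emph{all-pairs connectivity augmentation} problem, we are given an undirected graph $G=(V,E)$ and a list of vertex pairs $uv$, each with an integer requirement $r(u,v)>0$. We must add edges of minimum total weight so that the edge connectivity of every listed pair is at least its requirement. New edges may join any two vertices, and an edge of integer weight $w$ stands for $w$ parallel unit edges. Frank~\cite{Frank92} proved a min-max theorem for this problem and solved it in polynomial time.

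Frank's algorithm rests on \emph{splitting-off}. To split off two unit edges $ux$ and $xv$ at a vertex $x$ is to replace them by the edge $uv$. Suppose that $x$ has even degree and is not incident to a cut edge. Lov\'asz~\cite{Lovasz79} studied when its edges can be split off without reducing the global connectivity of the other vertices. Mader~\cite{Mader78} proved that they can all be split off without changing the connectivity of \emph{any} pair of other vertices. The \emph{all-pairs splitting-off} problem is to find such a pairing.

We write $n$ for the number of vertices and $m$ for the size of the input, counting vertices, weighted edges and listed pairs. Weights and requirements are integers bounded by a polynomial in $m$. Let $F(m)\ge m$ be the time for a deterministic maximum flow computation on $m$ edges, with the usual assumption $F(2m)=O(F(m))$. It is known that $F(m)=m^{1+o(1)}$~\cite{CKL22,BCP23}.

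Fast algorithms for the two problems have so far needed uniform requirements. For global connectivity, a long line of work~\cite{WN87,Gabow94,NI97,BK00,CLP22a} led to the randomized $\tO(m)$-time algorithms of Cen, Li and Panigrahi~\cite{CLP22b}.\footnote{The notation $\tO(\cdot)$ suppresses factors polylogarithmic in $m$.} Cen, He, Li and Panigrahi~\cite{CHLP23} then solved the \emph{Steiner} case, in which one target applies to all pairs from a set of terminals. Their algorithms are randomized and use polylogarithmically many maximum flows.

For general requirements, the best algorithms known to us handle one vertex or one pair of vertices at a time. The splitting-off algorithm of Lau and Yung~\cite{LY13} makes $O(n)$ attempts, each of which needs a Gomory-Hu tree. The greedy first step of Frank's algorithm can be carried out with $n$ more trees (see \cite[Section~2.1]{CHLP23}). Even with almost-linear time Gomory-Hu trees~\cite{ALPS23,AKL25}, this gives running times of about $mn$. Lau and Yung also give a randomized bound of $\tO(m+nr_{\max}^3)$ for unweighted graphs, where $r_{\max}$ is the largest requirement; it is near-linear only when $r_{\max}$ is small. We remove the factor of $n$ with no restriction on the requirements, and we use no randomness.

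\begin{theorem}\label{thm:main}
All-pairs connectivity augmentation and all-pairs splitting-off can be solved deterministically in $\tO(F(m))$ time. In particular, both can be solved deterministically in $m^{1+o(1)}$ time.
\end{theorem}

Theorem~\ref{thm:main} contains the main theorem of~\cite{CHLP23} as the special case of a single target, and derandomizes it. For augmentation, the cost of a flow computation cannot be avoided: if the only listed pair is $st$ and its requirement $\tau$ is large, the optimum is $\tau$ minus the maximum $s$-$t$ flow value. We derive the theorem from the following reduction and the Gomory-Hu tree algorithms stated in Theorem~\ref{thm:gh}.

\begin{theorem}\label{thm:reduction}
Both problems can be solved deterministically by $O(\log^4 m)$ Gomory-Hu tree computations on graphs of size $O(m\log^2 m)$ with polynomially bounded weights, and $\tO(m)$ additional time. The output has $O(n\log^2 m)$ distinct edges.
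\end{theorem}

For weights and requirements up to an arbitrary bound $W$, the same proof gives $O(\log^3 m\,\log(mW))$ tree computations on graphs of size $O(m\log m\log(mW))$. We do not know whether the dependence on $W$ can be removed.

\subsection{Our Techniques}

The \emph{deficit} of a vertex set is the largest requirement that it separates minus its cut value. A \emph{cover} is a vector on the vertices whose sum over each set is at least the deficit of that set. Thus a cover describes edges to a new external vertex that meet all requirements. As in~\cite{Frank92} and later work, we first find a minimum cover, a step called \emph{external augmentation}, and then split off the external vertex.

\paragraph{External Augmentation on a Gomory-Hu Tree.}
The algorithms of~\cite{BK00,CLP22a,CLP22b,CHLP23} are organized around a laminar family of extreme or supreme sets, whose definition depends on having a single target. We use a weaker property that holds for all requirements: every set of positive deficit has a subset, of no smaller deficit, that is connected in a Gomory-Hu tree. This lets us work upward through a centroid decomposition of the tree, somewhat as~\cite{CHLP23} works through a heavy-light decomposition of supreme sets. Once the subtrees around a centroid are covered, every set that is still deficient contains the centroid. The deficit is supermodular on these sets, and a second divide and conquer covers them within prescribed degree bounds (Section~\ref{sec:external}).

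\paragraph{Halving the Largest Deficit.}
The main step is a lemma that allows many edges to be split off at once. Let the largest deficit be at most $2\theta$, and lower every requirement by $\theta$. Take a minimum cover for the lowered requirements, together with disjoint sets that certify its optimality. We show that \emph{every} way of pairing the units of this cover across different certifying sets is safe for the \emph{original} requirements (Lemma~\ref{lem:batch}). The reason is that a set containing a new edge overlaps two certifying sets, and each of them has about $\theta$ external edges to spare.

One such pairing need not reduce the largest deficit. But afterwards the certifying sets can be contracted, and all but one of the next certifying sets contain at least two of them. So after $O(\log n)$ rounds no certifying set is left, and the largest deficit is at most $\theta$ (Section~\ref{sec:halving}). Bern\'ath and Kir\'aly~\cite{BK12} proved that a \emph{single} safe pair exists whenever the largest deficit is at least $2$, for any symmetric skew-supermodular function. Our lemma can be seen as a batch version of their result.

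\paragraph{Removing the Last Unit by Matchings.}
As in~\cite{BK00,CHLP23}, a largest deficit of $1$ needs separate treatment. In~\cite{CHLP23} it is handled by repeatedly sampling a matching until one is safe, and the analysis uses a cyclic order in which all minimum Steiner cuts are intervals. For general requirements there is no such order. We keep the idea of matching a constant fraction of the vertices in each round, but we repair an unsafe matching rather than discard it. A short application of Mader's theorem shows that one of six fixed matchings keeps a constant fraction of its edges after the repair (Section~\ref{sec:last}).

\subsection{Related Work}

The skew-supermodularity of deficits, the min-max formula for minimum covers, and the special treatment of components that have only unit requirements are due to Frank~\cite{Frank92}. We prove the versions we need, because our algorithms depend on the proofs. Contracting tight sets is a standard device in proofs of Mader's theorem~\cite{Mader78,Frank92b}. The recursion in Section~\ref{sec:pivot} follows the decomposition method for polymatroid bases of Fujishige~\cite{Fuj80} and Groenevelt~\cite{Gro91}.

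B\'erczi, Chandrasekaran, Kir\'aly and Kulkarni~\cite{BCKK24a,BCKK24b} give strongly polynomial algorithms for splitting-off and augmentation in hypergraphs. When the new edges must come from a given set, augmentation is NP-hard; see Korhonen and Thorup~\cite{KT26} for recent parameterized algorithms. We do not consider that version.

\section{Preliminaries}\label{sec:prelim}

We write $d(X)$ for the total weight of edges with exactly one end in $X$, and $\lambda(u,v)$ for the value of a minimum $u$-$v$ cut. A subscript names the graph when needed. A \emph{cut edge} is an edge of weight $1$ whose removal separates its ends. Vectors are nonnegative and integral, $g(X)=\sum_{v\in X}g(v)$, and $\chi_Q$ is the indicator vector of $Q$. Graphs that we add may have loops, which count twice in the degree. A set $X$ \emph{splits} a set $L$ if both $L\cap X$ and $L\setminus X$ are nonempty.

A \emph{Gomory-Hu tree}~\cite{GH61} of a graph is a weighted tree on the same vertices with the following property. For all $u\ne v$, a lightest edge on the $u$-$v$ path has weight $\lambda(u,v)$, and deleting it partitions the vertices into a minimum $u$-$v$ cut. We use two known results.

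\begin{theorem}[\cite{AKL25,PY26}]\label{thm:gh}
A Gomory-Hu tree of a graph of size $m$ with polynomially bounded integer weights can be computed deterministically in $m^{1+o(1)}$ time~\cite{AKL25}, and deterministically in $\tO(F(m))$ time~\cite[Theorem~1.1]{PY26}.
\end{theorem}

\begin{theorem}[Mader~\cite{Mader78}; see also~\cite{Frank92b}]\label{thm:mader}
If a vertex $x$ has even degree and is not incident to a cut edge, then its edges can be paired and split off so that $\lambda(u,v)$ is unchanged for all $u,v\ne x$.
\end{theorem}

We refer to one Gomory-Hu tree computation as a \emph{tree call}. Independent tree calls count as one call on the disjoint union of their graphs. Indeed, the edges of positive weight in the resulting tree form Gomory-Hu trees of the connected components, and these can be joined arbitrarily by edges of weight zero.

\subsection{Deficits and Covers}

\begin{definition}[Instances]
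An \emph{instance} consists of a ground set $U$, a \emph{sink} $o\notin U$, a weighted graph on $U\cup\{o\}$, and a list of pairs in $U\cup\{o\}$ with requirements $r$. Let $R(X)$ be the largest requirement of a listed pair with exactly one end in $X$, or $0$ if there is none. The \emph{deficit function} of the instance is
\[ f(X)=R(X)-d(X),\qquad X\subseteq U. \]
A set is \emph{deficient} if its deficit is positive. The instance is \emph{plain} if no edge or listed pair meets $o$.
\end{definition}

Note that $f(\emptyset)=0$, so $\max f\ge 0$. In a plain instance, $f(X)=f(U\setminus X)$. Three operations turn an instance into another one.
\begin{itemize}
\item To \emph{subtract} a vector $g$, add an edge $vo$ of weight $g(v)$ for each $v$. The new deficit is $f-g$.
\item To \emph{contract} a set $L\subseteq U$, identify its vertices. This keeps the sets that do not split $L$, with their deficits.
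\item To \emph{restrict} to $C\subseteq U$, identify $U\setminus C$ with $o$. This keeps the subsets of $C$, with their deficits.
\end{itemize}
After each operation we drop loops, merge parallel edges by adding weights, and merge parallel pairs by keeping the larger requirement.

\begin{fact}[Skew-supermodularity~\cite{Frank92}]\label{fact:skew}
For any $X,Y\subseteq U$, at least one of the following holds:
\begin{align}
f(X)+f(Y)&\le f(X\cap Y)+f(X\cup Y),\label{eq:sup}\\
f(X)+f(Y)&\le f(X\setminus Y)+f(Y\setminus X).\label{eq:neg}
\end{align}
\end{fact}
\begin{proof}
The function $-d$ satisfies both inequalities, so it suffices to prove that $R$ satisfies one. Let $a,b,c,z$ be the values of $R$ on $X\cap Y$, $X\setminus Y$, $Y\setminus X$ and $X\cup Y$. By considering where the ends of a listed pair lie, we see that $R(X)$ is at most both $\max\{a,b\}$ and $\max\{c,z\}$. Likewise $R(Y)$ is at most both $\max\{a,c\}$ and $\max\{b,z\}$. If the smallest of the four values is $b$ or $c$, then $R(X)+R(Y)\le a+z$. Otherwise $R(X)+R(Y)\le b+c$.
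\end{proof}

\begin{lemma}\label{lem:max}
A set of maximum deficit can be found with one tree call and near-linear additional time.
\end{lemma}
\begin{proof}
If $X$ is deficient and the pair $uv$ attains $R(X)$, then $f(X)\le r(u,v)-\lambda(u,v)$. Conversely, for any listed pair $uv$, the side of a minimum $u$-$v$ cut that avoids $o$ has deficit at least $r(u,v)-\lambda(u,v)$. So we maximize this difference by path-minimum queries in the tree. We return the corresponding side if the maximum is positive, and $\emptyset$ otherwise.
\end{proof}

\begin{definition}[Covers and subpartitions]
A vector $\gamma$ on $U$ \emph{covers} $f$ if $\gamma(X)\ge f(X)$ for all $X\subseteq U$. A \emph{subpartition} is a family $\cL$ of disjoint subsets of $U$, and its \emph{value} is $f(\cL)=\sum_{L\in\cL}f(L)$. Let $\Phi(f)$ be the largest value of a subpartition. A subpartition is \emph{optimal} if it has value $\Phi(f)$ and all its members are deficient.
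\end{definition}

\begin{fact}\label{fact:slack}
Every cover $\gamma$ and every subpartition $\cL$ satisfy $\gamma(U)\ge f(\cL)$. If equality holds, then $\gamma(L)=f(L)$ for each $L\in\cL$, and $\gamma$ is zero outside the members of $\cL$.
\end{fact}
\begin{proof}
We have $\gamma(U)\ge\sum_{L\in\cL}\gamma(L)\ge f(\cL)$.
\end{proof}

Consider a plain instance with graph $G$, and join a new vertex $x$ to each $v\in U$ by an edge of weight $\beta(v)$. The resulting graph meets all requirements if and only if $\beta$ covers $f$. It has a cut edge at $x$ if and only if $\beta(C)=1$ for some component $C$ of $G$. Hence Theorem~\ref{thm:mader} has the following consequence.

\begin{corollary}\label{cor:mader}
Let $\beta$ cover the deficit $f$ of a plain instance. If $\beta(U)$ is even and no component $C$ of the graph has $\beta(C)=1$, then there is a graph $H$ on $U$ with degree vector $\beta$ and $d_H\ge f$.
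\end{corollary}

\section{Degree-Constrained External Augmentation}\label{sec:external}

This section constructs the subroutine on which the rest of the paper relies.

\begin{theorem}\label{thm:cover}
Given an instance of size $m$ and a cover $\beta$ of its deficit $f$, we can compute a cover $\gamma\le\beta$ with $\gamma(U)=\Phi(f)$ and an optimal subpartition. The algorithm makes $O(\log^2 m)$ tree calls on graphs of size $O(m)$ and takes $\tO(m)$ additional time.
\end{theorem}

By Fact~\ref{fact:slack}, $\gamma$ is a minimum cover. If there are no degree constraints, we set every entry of $\beta$ to the largest requirement.

\subsection{Structure of Deficient Sets}

\begin{lemma}\label{lem:tree}
Let $T$ be a Gomory-Hu tree of the graph of an instance. Every deficient set $X$ has a subset $Y$ that is connected in $T$ and satisfies $f(Y)\ge f(X)$.
\end{lemma}
\begin{proof}
Let the pair $ab$ attain $R(X)$, with $a\in X$. Choose an inclusion-minimal $Y$ with $a\in Y\subseteq X$ and $d(Y)\le d(X)$. Since $Y$ separates $a$ from $b$, we have $f(Y)\ge f(X)$.

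Suppose that the tree path from $a$ to some $y\in Y$ passes through a vertex $c\notin Y$. Delete a lightest edge on the tree path from $a$ to $c$, and let $A$ be the side containing $a$. Then $A$ is a minimum $a$-$c$ cut, and $y\notin A$. The set $A\cup Y$ also separates $a$ from $c$, so $d(A\cup Y)\ge d(A)$. Submodularity of $d$ gives $d(A\cap Y)\le d(Y)$, contradicting the minimality of $Y$.
\end{proof}

Next we identify sets that can be contracted without loss.

\begin{definition}[Solid sets]
A set $L\subseteq U$ is \emph{solid} if every subpartition of $L$ has value at most $f(L)$.
\end{definition}

In particular, $L$ is solid if some vector $g$ satisfies $g(Y)\ge f(Y)$ for all $Y\subseteq L$, with equality for $Y=L$.

\begin{lemma}\label{lem:solid}
Contracting disjoint solid sets changes neither $\max f$ nor $\Phi(f)$.
\end{lemma}
\begin{proof}
Contraction cannot increase either quantity. For the converse, let $L$ be solid. We modify a set, or a subpartition, so that it does not split $L$ and its value does not decrease. The modifications use only unions and differences of the given sets and $L$. So they cannot start to split another of the solid sets, and we may treat the solid sets one after another.

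For any set $X$, both $f(X\cap L)$ and $f(L\setminus X)$ are at most $f(L)$. Fact~\ref{fact:skew} therefore gives
\begin{equation}\label{eq:uncross}
\max\{f(X\cup L),\,f(X\setminus L)\}\ge f(X).
\end{equation}
This proves the claim for $\max f$.

Now let $X_1,\dots,X_t$ be the members of a subpartition that meet $L$. Put $M_0=L$, and for $j=1,\dots,t$ apply Fact~\ref{fact:skew} to $M_{j-1}$ and $X_j$. If \eqref{eq:sup} holds, put $j$ in a set $I$ and let $M_j=M_{j-1}\cup X_j$. Otherwise put $j$ in a set $J$ and let $M_j=M_{j-1}\setminus X_j$. As the $X_j$ are disjoint, $X_j\cap M_{j-1}=X_j\cap L$ and $X_j\setminus M_{j-1}=X_j\setminus L$. Summing the $t$ inequalities,
\[ f(L)+\sum_{j=1}^t f(X_j)\le f(M_t)+\sum_{j\in I}f(X_j\cap L)+\sum_{j\in J}f(X_j\setminus L). \]
The sum over $I$ is at most $f(L)$ because $L$ is solid. So we may replace $X_1,\dots,X_t$ by $M_t$ and the sets $X_j\setminus L$ for $j\in J$. The result is a subpartition in which only $M_t$ can meet $L$. Finally, use \eqref{eq:uncross} to replace $M_t$ by $M_t\cup L$ or $M_t\setminus L$.
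\end{proof}

\subsection{Instances with a Pivot}\label{sec:pivot}

A vertex is a \emph{pivot} of an instance if it belongs to every deficient set. If there is a pivot, then any two deficient sets $X,Y$ satisfy \eqref{eq:sup}: the sets $X\setminus Y$ and $Y\setminus X$ avoid the pivot, so \eqref{eq:neg} fails.

\begin{lemma}\label{lem:pivot}
Given an instance of size $m$ with a pivot $c$, and a cover $b$ of its deficit $f$, we can compute a cover $\delta\le b$ with $\delta(U)=\max f$. This takes $O(\log m)$ tree calls on graphs of size $O(m)$ and $\tO(m)$ additional time.
\end{lemma}
\begin{proof}
We recurse on the support of $b$. If $b=0$, return $0$. If the support is a single vertex $u$, then every deficient set contains $u$ and $\max f\le b(u)$, so we return $(\max f)\chi_{\{u\}}$.

Otherwise, divide the support as evenly as possible and write $b=b'+b''$ accordingly. Use Lemma~\ref{lem:max} to find a set $X$ maximizing $f-b'$. If the maximum is $0$, then $b'$ is a cover and we recurse with $b'$ in place of $b$. If it is positive, then $X$ is deficient, so $c\in X$. We solve two subproblems.
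\begin{enumerate}
\item \emph{The inner problem.} Subtract $b'$ and restrict to $X$. The vertex $c$ is a pivot, and $b''$ restricted to $X$ is a cover. Recursion gives a vector $\delta_1$ with $\delta_1(X)=f(X)-b'(X)$.
\item \emph{The outer problem.} Contract $X$, and subtract $f(X)$ at the contracted vertex. A set $Y\supseteq X$ now has deficit $f(Y)-f(X)$. Sets disjoint from $X$ are not deficient, so the contracted vertex is a pivot. By the choice of $X$, we have $f(Y)-f(X)\le b'(Y\setminus X)$ for $Y\supseteq X$. Thus $b'$ restricted to $U\setminus X$ is a cover. Recursion gives a vector $\delta_2$ on $U\setminus X$ of total at most $\max f-f(X)$.
\end{enumerate}
Return the vector $\delta$ that equals $b'+\delta_1$ on $X$ and $\delta_2$ elsewhere. Then $\delta\le b$ and $\delta(U)\le\max f$. For any deficient $Y$, inequality \eqref{eq:sup} gives
\[ f(Y)\le f(X\cap Y)+\bigl(f(X\cup Y)-f(X)\bigr)\le\delta(X\cap Y)+\delta(Y\setminus X)=\delta(Y). \]
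So $\delta$ is a cover, which also forces $\delta(U)=\max f$.

The recursion has depth $O(\log m)$, and the two subproblems are independent. Each subproblem consists of a sink, at most one contracted vertex (its pivot), and a set of original vertices. At a fixed depth these sets are disjoint. We may discard subproblems with $b=0$, so the sets are also nonempty. The size of a subproblem is linear in the number of its original vertices plus the number of edges and listed pairs that meet them. Hence the subproblems at one depth have total size $O(m)$ and can share one tree call.
\end{proof}

\subsection{Algorithm for Minimum Covers}

We compute a Gomory-Hu tree $T$ of the given instance once. Then we run Algorithm~\ref{alg:cover} on each component of $T-o$, and return the sum of the vectors and the union of the families.

\begin{algorithm2e}[t]
\caption{Minimum cover of a subtree.}\label{alg:cover}
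\SetKwInOut{Input}{Input}
\Input{A set $C\subseteq U$ that is connected in $T$.}
Let $c$ be a centroid of the tree $T[C]$.\\
Recurse on each component of $T[C]-c$. Let $\gamma_0$ be the sum of the returned vectors and $\cL_0$ the union of the returned families.\\
Let $f_0$ be the restriction of $f-\gamma_0$ to $C$.\\
Find a set $X$ maximizing $f_0$ after contracting the members of $\cL_0$.\\
\lIf{$f_0(X)=0$}{\Return $\gamma_0$ and $\cL_0$}
Apply Lemma~\ref{lem:pivot} to $f_0$, with pivot $c$ and cover $\beta-\gamma_0$, to get $\delta$.\\
\Return $\gamma_0+\delta$ and $\{X\}\cup\{L\in\cL_0:L\cap X=\emptyset\}$.
\end{algorithm2e}

\begin{lemma}\label{lem:cover-correct}
Algorithm~\ref{alg:cover} returns a vector $\gamma\le\beta$ on $C$ that covers the restriction of $f$ to $C$, and a subpartition $\cL$ of $C$ into deficient sets with $f(\cL)=\gamma(C)$.
\end{lemma}
\begin{proof}
We use induction on $|C|$. Let $Z\subseteq C\setminus\{c\}$ be deficient for $f$. By Lemma~\ref{lem:tree}, it has a subset $Y$ in one component of $T[C]-c$ with $f(Y)\ge f(Z)$. Thus $\gamma_0(Z)\ge\gamma_0(Y)\ge f(Z)$, and $c$ is a pivot for $f_0$. Also $\beta-\gamma_0$ covers $f_0$, so Lemma~\ref{lem:pivot} applies.

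By induction and Fact~\ref{fact:slack}, each $L\in\cL_0$ has $f_0(L)=0$, while $f_0\le0$ on its subsets. So $L$ is solid for $f_0$, and Lemma~\ref{lem:solid} gives $f_0(X)=\max f_0$. If this is zero, we are done. Otherwise $\gamma_0+\delta$ is a cover and $\delta(C)=f_0(X)$. The set $X$ splits no member of $\cL_0$, and $\gamma_0$ is zero outside these members. Therefore
\[ f(\cL)=f_0(X)+\gamma_0(X)+\sum_{L\in\cL_0:\,L\cap X=\emptyset}\gamma_0(L)=\delta(C)+\gamma_0(C).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
By Lemma~\ref{lem:tree}, covering the subsets of each component of $T-o$ covers all subsets of $U$. Lemma~\ref{lem:cover-correct} and Fact~\ref{fact:slack} now give correctness.

The centroid recursion has depth $O(\log m)$. The sets $C$ at one depth are disjoint, so the instances restricted to them have total size $O(m)$. We process these instances together, starting from the largest depth. Each depth takes $O(\log m)$ tree calls by Lemmas~\ref{lem:max} and~\ref{lem:pivot}.
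\end{proof}

\section{Algorithm for Splitting-Off}\label{sec:splitting}

Let $G^+$ be the input graph on $V\cup\{x\}$, where $x$ has even degree and is not incident to a cut edge. Put $G=G^+-x$, and let $\beta(v)$ be the weight of the edge $vx$.

We first encode the connectivities to be preserved. Compute a Gomory-Hu tree of $G^+$ and contract a heaviest tree edge at $x$. This leaves the minimum weight on the path between any two vertices of $V$ unchanged, since a path that loses the contracted edge keeps another edge at $x$. List the edges of the resulting tree on $V$, with their weights as requirements. Then
\[ R(X)=\max\{\lambda_{G^+}(u,v):u\in X,\ v\in V\setminus X\}\qquad\text{for }\emptyset\ne X\subsetneq V. \]
Let $p$ be the deficit of this plain instance on $G$. The vector $\beta$ covers $p$.

\begin{definition}[Admissible graphs]
A graph $H$ on $V$ with degree vector $h\le\beta$ is \emph{admissible} if $\beta-h$ covers $p-d_H$. To \emph{split off} $H$ is to replace $G$, $\beta$ and $p$ by $G+H$, $\beta-h$ and $p-d_H$.
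\end{definition}

From now on $G$, $\beta$ and $p$ denote the current objects. The requirements stay fixed. We only split off admissible graphs, so $\beta$ always covers $p$ and $\beta(V)$ is always even. Once $\max p=0$, the graph $G$ alone meets all requirements, and we pair the remaining edges at $x$ arbitrarily. Splitting-off never increases a connectivity, so this solves the problem. We reach $\max p=0$ in two stages:
\begin{enumerate}
\item[(a)] halve $\max p$ repeatedly until it is at most $1$ (Section~\ref{sec:halving});
\item[(b)] remove the last unit of deficit using matchings (Section~\ref{sec:last}).
\end{enumerate}

\subsection{Halving the Largest Deficit}\label{sec:halving}

A \emph{phase} begins when $K=\max p\ge2$. It fixes $\theta=\lceil K/2\rceil$. Deficits only decrease, so $\max p\le2\theta$ throughout the phase. Let $q$ be the deficit of the current graph when each requirement $r$ is replaced by $\max\{r-\theta,0\}$. Then $q\le p$, so $\beta$ covers $q$. Moreover,
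\begin{equation}\label{eq:pq}
p(X)\le q(X)+\theta\quad\text{for all }X,\qquad\text{with equality if }q(X)>0.
\end{equation}
The phase, given in Algorithm~\ref{alg:phase}, runs in \emph{rounds} until no set is deficient for $q$. At that point $\max p\le\theta$.

\begin{algorithm2e}[t]
\caption{One phase with threshold $\theta$.}\label{alg:phase}
$\cL\gets\emptyset$.\\
\While{$\max q>0$}{
Contract the members of $\cL$ in the instance for $q$ and find an optimal subpartition. Undo the contraction and let this subpartition be the new $\cL$.\label{line:sub}\\
In the uncontracted instance, find a minimum cover $\gamma\le\beta$ of $q$.\label{line:cov}\\
List the $N=\gamma(V)$ units of $\gamma$ so that the units of each vertex, and those of each member of $\cL$, are consecutive.\\
Let $H$ join unit $j$ to unit $j+\lceil N/2\rceil$ for $1\le j\le\lfloor N/2\rfloor$. Split off $H$.
}
\end{algorithm2e}

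Lines~\ref{line:sub} and~\ref{line:cov} use Theorem~\ref{thm:cover}. The graph $H$ has $O(n)$ distinct edges, and it can be built in $O(n)$ time by scanning the two halves of the list one vertex at a time. The key property is the following.

\begin{lemma}\label{lem:batch}
Suppose that $\beta$ covers $p$ and $\max p\le2\theta$. Let $\gamma\le\beta$ be a minimum cover of $q$, and let $\cL$ be an optimal subpartition for $q$. Let $H$ be any graph with degree vector $h\le\gamma$ whose edges all join distinct members of $\cL$. Then $H$ is admissible.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:cover}, $\gamma(V)=q(\cL)$. So Fact~\ref{fact:slack} and \eqref{eq:pq} give
\begin{equation}\label{eq:tight}
p(Y)\le\theta+\gamma(Y)\quad\text{for all }Y\subseteq V,\qquad p(L)=\theta+\gamma(L)\quad\text{for all }L\in\cL.
\end{equation}
Suppose that $H$ is not admissible, and let $X$ be an inclusion-minimal set with
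\begin{equation}\label{eq:violator}
p(X)-d_H(X)>(\beta-h)(X).
\end{equation}
Then $p(X)>0$. Since $\beta(X)\ge p(X)$, we also have $h(X)>d_H(X)$, so some edge of $H$ has both ends in $X$. Let $L_1$ and $L_2$ be the two members of $\cL$ that contain its ends, and put $Z=L_1\cup L_2$.

First suppose that $X$ and $L_i$ satisfy \eqref{eq:neg} for some $i\in\{1,2\}$. By \eqref{eq:tight},
\[ p(X\setminus L_i)\ge p(X)+p(L_i)-p(L_i\setminus X)\ge p(X)+\gamma(X\cap L_i). \]
On the other hand, $d_H(X\setminus L_i)\le d_H(X)+h(X\cap L_i)$. Since $h\le\gamma$, passing from $X$ to $X\setminus L_i$ does not decrease the left side of \eqref{eq:violator}. It does not increase the right side. This contradicts the minimality of $X$.

Hence $X$ and $L_i$ satisfy \eqref{eq:sup} for both values of $i$, and
\[ \beta(X\cap L_i)\ge p(X\cap L_i)\ge p(X)+\theta+\gamma(L_i)-p(X\cup L_i). \]
Add these two inequalities and subtract $\gamma(X\cap Z)$:
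\begin{equation}\label{eq:spare}
(\beta-\gamma)(X\cap Z)\ge2p(X)+2\theta+\gamma(Z\setminus X)-p(X\cup L_1)-p(X\cup L_2).
\end{equation}
Now apply Fact~\ref{fact:skew} to $X\cup L_1$ and $X\cup L_2$. Their intersection is $X$, their union is $X\cup Z$, and their differences are $L_1\setminus X$ and $L_2\setminus X$. Using $\max p\le2\theta$ and \eqref{eq:tight}, we get
\[ p(X\cup L_1)+p(X\cup L_2)\le\max\bigl\{p(X)+2\theta,\ 2\theta+\gamma(Z\setminus X)\bigr\}\le p(X)+2\theta+\gamma(Z\setminus X). \]
Substituting in \eqref{eq:spare} yields $(\beta-h)(X)\ge(\beta-\gamma)(X\cap Z)\ge p(X)$, which contradicts \eqref{eq:violator}.
\end{proof}

\begin{lemma}\label{lem:phase}
Every graph split off by Algorithm~\ref{alg:phase} is admissible, and the algorithm stops after at most $1+\log_2 n$ rounds.
\end{lemma}
\begin{proof}
We prove by induction that the family $\cL$ found in Line~\ref{line:sub} is an optimal subpartition for $q$ in the uncontracted instance. This is clear in the first round. Assume that it holds in some round.

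By Fact~\ref{fact:slack}, $\gamma$ is zero outside the members of $\cL$. By the same fact and the symmetry of $q$, each $L\in\cL$ satisfies
\[ 0<\gamma(L)=q(L)=q(V\setminus L)\le\gamma(V\setminus L). \]
Thus $|\cL|\ge2$, and each member occupies at most $N/2$ consecutive positions of the list. So every edge of $H$ joins distinct members, and $H$ is admissible by Lemma~\ref{lem:batch}. Its degree vector $h$ falls short of $\gamma$ by at most one unit in total.

Let $q'=q-d_H$. If $Y\subseteq L\in\cL$, then no edge of $H$ lies inside $Y$, so $d_H(Y)=h(Y)$. Hence $q'(Y)\le(\gamma-h)(Y)$, with equality for $Y=L$. So the members of $\cL$ are solid for $q'$. If there is a next round, Lemma~\ref{lem:solid} shows that its family $\cL'$ is optimal in the uncontracted instance. This completes the induction.

To bound the number of rounds, let $X\in\cL'$. Then $\gamma(X)\ge q(X)>d_H(X)$. So either $\gamma(X)>h(X)$ or $h(X)>d_H(X)$. In the first case $X$ contains the vertex with the unpaired unit, and in the second it contains both ends of an edge of $H$. The set $X$ splits no member of $\cL$. It follows that each member of $\cL'$ contains at least two members of $\cL$, with at most one exception that contains at least one. Therefore
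\[ |\cL'|-1\le(|\cL|-1)/2. \]
Since $1\le|\cL|-1<n$ in every round, the bound follows.
\end{proof}

\subsection{Removing the Last Unit by Matchings}\label{sec:last}

We now have $\max p\le1$. We maintain a set $Q$ with $\chi_Q\le\beta$ that meets every deficient set; equivalently, $\chi_Q$ covers $p$. Initially $Q$ is the support of $\beta$. Each round shrinks $Q$ by a constant factor, until $|Q|\le3$.

\begin{fact}\label{fact:connected}
When $\max p\le1$, the support of $\beta$ lies in one component of $G$.
\end{fact}
\begin{proof}
Let $u\ne v$ be neighbors of $x$ in $G^+$. There is no cut edge at $x$, so $\lambda_{G^+}(u,x)$ and $\lambda_{G^+}(v,x)$ are at least $2$. Hence $\lambda_{G^+}(u,v)\ge2$. A component of $G$ containing $u$ but not $v$ would thus have deficit at least $2$.
\end{proof}

Call a pair $\{a,b\}\subseteq Q$ \emph{good} if no deficient set $X$ has $X\cap Q=\{a,b\}$.

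\begin{lemma}\label{lem:four}
Every set $A$ of four vertices of $Q$ contains a good pair.
\end{lemma}
\begin{proof}
If $Q=A$, let $g=\chi_A$. Otherwise, contract $Q\setminus A$ to a vertex $t$ and let $g=\chi_A+2\chi_{\{t\}}$. In both cases $g$ is a cover of even total. Its support lies in one component, by Fact~\ref{fact:connected}. Corollary~\ref{cor:mader} gives a graph $H$ with degree vector $g$ that crosses every deficient set of this instance.

At most two vertices of $A$ are joined to $t$, so $H$ has an edge $ab$ with $a,b\in A$. A set $X$ with $X\cap Q=\{a,b\}$ survives the contraction and has $d_H(X)=0$. So it is not deficient.
\end{proof}

A matching of good pairs need not be admissible, because a deficient set may meet $Q$ in several matched pairs. The next lemma repairs this.

\begin{lemma}\label{lem:repair}
Let $M$ be a matching on $Q$ that contains $k$ good pairs. With one application of Theorem~\ref{thm:cover}, we can find $M'\subseteq M$ with $|M'|\ge k/2$ such that $Q\setminus V(M')$ meets every set that is deficient for $p-d_{M'}$. In particular, $M'$ is admissible.
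\end{lemma}
\begin{proof}
Consider the instance with deficit $f=p-d_M-\chi_{Q\setminus V(M)}$. We have $f\le1$. Moreover, $f(X)=1$ exactly when $p(X)=1$ and $X\cap Q$ is a union of pairs of $M$, which is then nonempty. So $\chi_{V(M)}$ covers $f$. Theorem~\ref{thm:cover} gives a minimum cover $\chi_S$ with $S\subseteq V(M)$, and an optimal subpartition $\cL$. By Fact~\ref{fact:slack}, each member of $\cL$ contains exactly one vertex of $S$, and each vertex of $S$ lies in a member. Let $M'$ consist of the pairs of $M$ that are disjoint from $S$.

Suppose that $p(X)=1$, $d_{M'}(X)=0$ and $X\cap Q\subseteq V(M')$. Then $X\cap Q$ is a union of pairs of $M'$, so $f(X)=1$. Hence $X$ meets $S$. This is impossible because $S\subseteq Q\setminus V(M')$. Thus $\chi_{Q\setminus V(M')}$ covers $p-d_{M'}$. As $\chi_{Q\setminus V(M')}\le\beta-\chi_{V(M')}$, the matching $M'$ is admissible.

Now let $e\in M\setminus M'$ be good. It has an end in $S$, so it lies inside some $L\in\cL$. Since $e$ is good, $L$ contains another pair of $M$. That pair belongs to $M'$, because $L$ has only one vertex of $S$. Distinct pairs $e$ give distinct sets $L$. So at most $|M'|$ good pairs lie outside $M'$, and $k\le2|M'|$.
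\end{proof}

A round proceeds as follows. Form $\lfloor|Q|/4\rfloor$ disjoint ordered quadruples from $Q$. For each of the six pairs of positions, form the matching that takes those two positions in every quadruple. Apply Lemma~\ref{lem:repair} to all six matchings, split off the largest resulting $M'$, and delete $V(M')$ from $Q$.

\begin{lemma}\label{lem:last}
After $O(\log n)$ rounds we have $|Q|\le3$. Then $O(1)$ further tree calls find an admissible graph whose splitting-off leaves $\max p=0$.
\end{lemma}
\begin{proof}
Let $|Q|\ge4$. By Lemma~\ref{lem:four}, one of the six matchings has at least $\lfloor|Q|/4\rfloor/6\ge|Q|/42$ good pairs. By Lemma~\ref{lem:repair}, the round deletes at least $|Q|/42$ vertices from $Q$ and maintains the invariant.

Let $|Q|\le3$. Since $\beta(V)$ is even, there is a vector $g$ with $\chi_Q\le g\le\beta$ and $g(V)\in\{0,2,4\}$. By Fact~\ref{fact:connected} and Corollary~\ref{cor:mader}, some pairing $H$ of the units of $g$ satisfies $d_H\ge p$. There are at most three pairings, and we test each by Lemma~\ref{lem:max}.
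\end{proof}

\subsection{Running Time}

\begin{proof}[Proof of Theorem~\ref{thm:reduction} for splitting-off]
Correctness follows from Lemmas~\ref{lem:phase}, \ref{lem:repair} and~\ref{lem:last}. A phase replaces the largest deficit $K\ge2$ by at most $\lceil K/2\rceil$. Initially $K$ is polynomial in $m$, so there are $O(\log m)$ phases. The two stages therefore take $O(\log^2 m)$ rounds in total.

Each round adds $O(n)$ distinct edges, and so does the final arbitrary pairing. Hence the output has $O(n\log^2 m)$ distinct edges, and every instance has size $O(m\log^2 m)$. Each round applies Theorem~\ref{thm:cover} and Lemma~\ref{lem:max} a constant number of times. This gives $O(\log^4 m)$ tree calls and $\tO(m)$ additional time. Every weight in these calls is a sum of polynomially many input weights, requirements and deficits, so it is polynomially bounded.
\end{proof}

\begin{remark}
The parity of $d(x)$ is used only after $|Q|\le3$. If $d(x)$ is odd and there is no cut edge at $x$, we can instead keep $\chi_Q$ and pair the other units arbitrarily. This splits off all but at most three edges at $x$.
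\end{remark}

\section{Algorithm for Connectivity Augmentation}\label{sec:augmentation}

Let $G=(V,E)$ and the listed pairs be the input. We want to split off a minimum cover, but the external vertex may be incident to cut edges. Following Frank~\cite{Frank92}, we first remove the components that cause this.

Call a component $C$ of $G$ \emph{marginal} if every listed pair inside $C$ already meets its requirement, and every listed pair with exactly one end in $C$ has requirement $1$. One tree call identifies these components. Let $V'$ be the union of the other components. A \emph{group} is a connected component of the graph formed by $E$ and the listed pairs together. In any feasible solution, the vertices of a group are connected to each other. Let $z$ be the number of groups disjoint from $V'$, and let $\mu$ be the number of marginal components minus $z$.

The algorithm has three steps.
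\begin{enumerate}
\item In each group, choose a root component, non-marginal if possible. Join every other marginal component of the group to the root by a unit edge. These $\mu$ edges form a graph $H_0$.
\item Form a plain instance on $G[V']$. Keep the listed pairs inside $V'$, and for each group add a spanning star of pairs with requirement $1$ on its vertices in $V'$. Let $p'$ be the deficit, and compute a minimum cover $\gamma$ of $p'$. If $\gamma(V')$ is odd, add one unit to $\gamma$ at any vertex.
\item Join a new vertex $x$ to $G[V']$ with edge weights $\gamma$. Split off $x$ by the algorithm of Section~\ref{sec:splitting} to obtain a graph $H'$. Output $H_0+H'$.
\end{enumerate}

\begin{lemma}\label{lem:aug-feasible}
The output is feasible and has weight $\mu+\lceil\Phi(p')/2\rceil$.
\end{lemma}
\begin{proof}
We first check that $x$ has no cut edge. Let $C$ be a non-marginal component. If a pair with requirement at least $2$ has exactly one end in $C$, then its other end is also in $V'$, and $p'(C)\ge2$. Otherwise some pair inside $C$ does not meet its requirement, and both sides of a minimum cut for it in $G[C]$ are deficient. In either case $\gamma(C)\ge2$.

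So Step~3 is valid, and $G[V']+H'$ meets all requirements of the instance in Step~2. This accounts for the pairs inside $V'$. The pairs inside a marginal component were already satisfied. Every other listed pair has requirement $1$ and lies in one group, and each group is connected in $G+H_0+H'$. Finally, $H'$ has weight $\gamma(V')/2=\lceil\Phi(p')/2\rceil$.
\end{proof}

\begin{lemma}\label{lem:aug-optimal}
Every feasible solution $H$ has weight at least $\mu+\Phi(p')/2$.
\end{lemma}
\begin{proof}
Regard $H$ as a set of unit edges, of which $e_0$ lie inside $V'$. Let $P_1,\dots,P_l$ be the components of $(G+H)-V'$. Suppose that $P_i$ consists of $n_i$ marginal components and is joined to $V'$ by $e_i$ edges, all of which belong to $H$. At least $n_i-1$ edges of $H$ lie inside $P_i$. If $e_i=0$, then $P_i$ is a union of groups disjoint from $V'$, so this happens for at most $z$ indices $i\ge1$. With $I=\{i\ge1:e_i\ge2\}$, we get
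\[ |H|\ge e_0+\sum_{i=1}^l(n_i-1+e_i)\ge\mu+e_0+\sum_{i\in I}(e_i-1)\ge\mu+\frac12\Bigl(2e_0+\sum_{i\in I}e_i\Bigr). \]
Delete from $G+H$ the sets $P_i$ with $e_i\le1$. This changes no connectivity between vertices of $V'$. So the degrees of the remaining edges of $H$ at the vertices of $V'$ form a cover of $p'$. Its total is $2e_0+\sum_{i\in I}e_i$, which is therefore at least $\Phi(p')$.
\end{proof}

Lemmas~\ref{lem:aug-feasible} and~\ref{lem:aug-optimal} show that the output is optimal. The running time is dominated by one application of Theorem~\ref{thm:cover} and one splitting-off computation. This completes the proof of Theorem~\ref{thm:reduction}, and Theorem~\ref{thm:main} follows from Theorem~\ref{thm:gh}.

Because Theorem~\ref{thm:cover} respects upper bounds, the algorithm also handles degree constraints.

\begin{corollary}\label{cor:degree}
Let $G$ be connected, and suppose that the new edges may have degree at most $\beta(v)$ at each vertex $v$. In deterministic $\tO(F(m))$ time we can find a minimum weight augmentation obeying these bounds, or report that none exists.
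\end{corollary}
\begin{proof}
Let $p$ be the deficit of the input. The degree vector of a solution is a cover of $p$ with even total. So a solution has weight at least $\lceil\Phi(p)/2\rceil$, and it can exist only if $\beta$ covers $p$ and $\beta(V)\ge2\lceil\Phi(p)/2\rceil$. We test these conditions by Lemma~\ref{lem:max} and Theorem~\ref{thm:cover}. If they hold, take a minimum cover $\gamma\le\beta$, and add one unit within the bounds if its total is odd. Since $G$ is connected, the external vertex has no cut edge. Splitting it off gives a solution of weight $\lceil\Phi(p)/2\rceil$.
\end{proof}

\end{document}
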